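\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
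\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\Dil}{\mathsf{D}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Decoupling for translation-dilation invariant systems]{Decoupling inequalities for translation-dilation invariant systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25 (Primary) 11L15, 94A17 (Secondary)}

\begin{document}

\begin{abstract}
We determine the sharp $\ell^qL^p$ decoupling exponent, for $p,q\ge2$, of every translation-dilation invariant system of real polynomials, in any dimension and of any degree.
The case of degree two is the theorem of Guo, Oh, Zhang and Zorin-Kranich on quadratic forms.
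As applications we obtain sharp mean value estimates for all such systems that consist of monomials, and for all such systems with integer coefficients in two variables.
The proof rests on an inequality for Shannon entropy.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $d\ge1$. Let $\cF$ be a finite-dimensional space of real polynomials on $\R^d$ that contains the affine functions and is preserved by all substitutions $\xi\mapsto a+r\xi$, where $a\in\R^d$ and $r>0$.
We call $\cF$ a \emph{translation-dilation invariant system}, or just a \emph{system}.
A system is closed under differentiation, and it splits as $\cF_0\oplus\dots\oplus\cF_k$, where $\cF_j\ne0$ consists of forms of degree $j$.
We call $k$ the degree of $\cF$, and
\[
\cK(\cF):=\sum_j j\dim\cF_j
\]
its homogeneous dimension. The same notation is used for any graded space of polynomials.

Choose bases of $\cF_1,\dots,\cF_k$, the first being $\xi_1,\dots,\xi_d$, and list them as $\Phi=(P_1,\dots,P_n)$.
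We study functions on $\R^n$ whose Fourier transforms live near the $d$-surface $\Phi([0,1]^d)$.
For each map $A(\xi)=a+r\xi$ there is a unique $T_A\in \mathrm{GL}_n(\R)$ with
\begin{equation}\label{eq:T}
x\cdot\Phi(A\xi)=x\cdot\Phi(a)+(T_Ax)\cdot\Phi(\xi)\qquad(x\in\R^n,\ \xi\in\R^d).
\end{equation}
For a cube $J=a_J+l(J)[0,1)^d$ put $A_J(\xi)=a_J+l(J)\xi$, $T_J=T_{A_J}$ and $\cA_J(\omega)=\Phi(a_J)+T_J^*\omega$, so that $\cA_J\circ\Phi=\Phi\circ A_J$.
Fix a bounded neighborhood $\cU$ of $\Phi([0,1]^d)$ and let $\cU_J:=\cA_J(\cU)$.
This is essentially a box with $\dim\cF_j$ sides of length $l(J)^j$ for each $j\ge1$.

For dyadic $\delta\le1$, write $\cP(\delta)$ for the set of dyadic subcubes of $[0,1)^d$ of side $\delta$.
The \emph{decoupling exponent} $\Gamma_{q,p}(\cF)$ is the infimum of all $\Gamma$ for which
\begin{equation}\label{eq:dec}
\Big\|\sum_{\Box\in\cP(\delta)}f_\Box\Big\|_{L^p(\R^n)}\lesssim\delta^{-\Gamma}\Big(\sum_{\Box\in\cP(\delta)}\|f_\Box\|_{L^p(\R^n)}^q\Big)^{1/q}
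\end{equation}
holds uniformly in $\delta$ and in $f_\Box\in L^p$ with $\supp\widehat{f_\Box}\subset\cU_\Box$.
It depends neither on $\cU$ nor on the bases (Lemma~\ref{lem:rescale}).

We recall for which systems this exponent has been found.
Bourgain and Demeter \cite{BD15} treated the paraboloid.
Bourgain, Demeter and Guth \cite{BDG16} treated the case $d=1$, that is, the moment curve, and deduced the main conjecture in Vinogradov's mean value theorem; see also Wooley \cite{Woo19}.
Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ} settled the case $k=2$, that is, all tuples of quadratic forms, for all $p,q\ge2$.

For $d\ge2$ and $k\ge3$, sharp $\ell^pL^p$ inequalities were obtained for special families.
Bourgain, Demeter and Guo \cite{BDGuo} and Guo and Zhang \cite{GZ19} handled the Parsell--Vinogradov systems, which consist of all polynomials of degree at most $k$.
Guo and Zorin-Kranich \cite{GZK20} extended this to the Arkhipov--Chubarikov--Karatsuba systems, spanned by the $\xi^\alpha$ with $\alpha_i\le k_i$ and $|\alpha|\le k$.
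Guo \cite{Guo20} handled the systems generated by one binary cubic form.
For general systems with integer coefficients, Parsell, Prendiville and Wooley \cite{PPW13} proved the sharp bound for the $2s$-th moment of the associated exponential sum when $s\ge n(k+1)$.
A recent efficient congruencing approach to certain bivariate systems is in \cite{Woo26}.
The decoupling problem for general systems was posed in \cite[Section 1.5]{GZK20}, together with the special case of general monomial systems.
It is pointed out there that the method of that paper already fails for the surface
\begin{equation}\label{eq:GZKexample}
(\xi_1,\ \xi_2,\ \xi_1^2,\ \xi_1\xi_2,\ \xi_1^3).
\end{equation}

We solve this problem. For linear subspaces $L\le H\le\R^d$, let $\cF|_H$ be the space of restrictions to $H$ of elements of $\cF$. Let $(\cF|_H)^L$ consist of those restrictions that are invariant under translation by $L$. Put
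\[
\cK(H,L):=\cK(\cF|_H)-\cK\big((\cF|_H)^L\big).
\]
Equivalently,
\begin{equation}\label{eq:Krank}
\cK(H,L)=\sum_{j=1}^k j\cdot\rank\Big(\cF_j\ni P\mapsto\big((\partial_vP)|_H\big)_{v\in L}\Big).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\cF$ be a translation-dilation invariant system on $\R^d$, of any degree.
If $2\le q\le p<\infty$, then
\begin{equation}\label{eq:main}
\Gamma_{q,p}(\cF)=\max_{L\le H\le\R^d}\Big(\dim H\Big(\frac12-\frac1q\Big)+\frac{\dim L}2-\frac{\cK(H,L)}p\Big).
\end{equation}
If $2\le p<q\le\infty$, then $\Gamma_{q,p}(\cF)=\Gamma_{p,p}(\cF)+d(1/p-1/q)$.
\end{theorem}

For $k=2$ this is \cite[Theorem 1.1]{GOZZ}, as we check in Section~\ref{sec:quadratic}.
No earlier decoupling theorem is used in the proof.
As in \cite{GOZZ}, the inequality at the sharp exponent carries a loss $C_\epsilon\delta^{-\epsilon}$. We do not quantify this loss; for the parabola see \cite{GMW24,LY26}.

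For $q=2$ only one subspace is needed. The next result extends \cite[Corollary 1.3]{GOZZ}.

\begin{corollary}[$\ell^2L^p$ decoupling]\label{cor:l2}
For $2\le p<\infty$,
\[
\Gamma_{2,p}(\cF)=\max_{H\le\R^d}\Big(\frac{\dim H}2-\frac{\cK(\cF|_H)}p\Big).
\]
This equals $\max(0,\frac d2-\frac{\cK(\cF)}p)$ for all $p$ if and only if $\cK(\cF|_H)\ge\frac{\dim H}d\cK(\cF)$ for all $H$.
\end{corollary}
\begin{proof}
By \eqref{eq:Krank}, $\cK(H,L)\ge\cK(L,L)=\cK(\cF|_L)$, which gives the formula.
The stated condition bounds the term of $H$ by $\frac{\dim H}{d}(\frac d2-\frac{\cK(\cF)}p)$, so it is sufficient.
Taking $p=2\cK(\cF)/d$ shows that it is necessary.
\end{proof}

We now describe the proof.
The scheme of \cite{BDG16,GZ19,GZK20} combines Brascamp--Lieb inequalities for osculating spaces, one order at a time, with decoupling inequalities of lower degree.
For a general system these inequalities can be saturated by different subspaces, and there is no evident reason for their combination to be sharp.
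We use instead a single Brascamp--Lieb inequality involving all orders, and we make no induction on the degree.

First we remove, at every scale, the contributions of frequencies that cluster near a variety.
We then pick a random point $x$, roughly with density $|f|^p$, where $f$ is the sum in \eqref{eq:dec}. We also pick a random decreasing chain of cubes, choosing each child in proportion to its local $L^2$ mass near $x$.
The chain determines a frequency $\xi$.
Let $h(\lambda_1,\dots,\lambda_k)$ be the entropy, given $\xi$, of the Taylor coefficients of the polynomial $x\cdot\Phi$ at $\xi$, where the coefficients of order $j$ are read with precision $K^{\lambda_j}$ for a large $K$.
Plancherel's theorem bounds the decoupling constant by increments of $h$ along and near the line spanned by $(1,2,\dots,k)$.
The Brascamp--Lieb inequality controls other increments of $h$.
The main observation is that $h$ becomes almost affine after averaging in the directions $(1,2,\dots,k)$ and $(1,1,\dots,1)$, because it is submodular (Lemma~\ref{lem:affine}).
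All increments are then expressed by the same $k$ slopes, and the two estimates fit together without loss.

Several ingredients are adapted from earlier work.
The removal step is a form of the Bourgain--Guth argument \cite{BG11}, following \cite[Section 5]{GOZZ}.
The idea of using scale-dependent Brascamp--Lieb inequalities \cite{BCCT10,Mal22} in decoupling comes from \cite{GOZZ}, and our lower bounds generalize the examples given there.
The entropy form of Brascamp--Lieb inequalities is due to Carlen and Cordero-Erausquin \cite{CC09}.
Averaging entropy over scales is a familiar device in fractal geometry \cite{HS12}.
Lemma~\ref{lem:affine} was suggested by the structure of homogeneous L-convex functions \cite{Mur03}, and it plays a role similar to that of the Ledrappier--Young formula \cite{LY85}.

\subsection*{Organization of the paper}
Section~\ref{sec:applications} applies Theorem~\ref{thm:main} to Diophantine systems, and Section~\ref{sec:examples} evaluates the exponent in examples.
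Section~\ref{sec:transversality} contains the Brascamp--Lieb inequality and Section~\ref{sec:entropy} the entropy inequality.
These give the upper bound for $q\le p$ in Section~\ref{sec:upper}.
The lower bound is in Section~\ref{sec:lower}, and the range $q>p$ is in Section~\ref{sec:q>p}.

\subsection*{Notation}
Implicit constants may always depend on $\Phi,\cU,p,q$.
We write $e(t)=e^{2\pi it}$, $\cN_\nu(\cdot)$ for the $\nu$-neighborhood of a set, and $\cP(J,\delta)$ for the dyadic subcubes of $J$ of side $\delta$.
The norm of a polynomial is the largest absolute value of a coefficient. A polynomial is \emph{normalized} if its norm is $1$.
The floor of a vector is taken in each coordinate.

We identify $x\in\R^n$ with the polynomial $x\cdot\Phi$ and write $x=(x_1,\dots,x_k)$ with $x_j\in\cF_j$. In particular $\R^d=\cF_1\subset\R^n$.
For $A(\xi)=a+r\xi$ we have $T_A=\Dil_r\tau_a$. Here $\Dil_r$ multiplies $x_j$ by $r^j$, and $(\tau_ax)_j$ is the term of degree $j$ in the Taylor expansion of $x$ at $a$.
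The matrix $\tau_a$ is unipotent, it fixes $\cF_1$ pointwise, and its entries are polynomials in $a$ of degree at most $k$.
We have $T_{A\circ A'}=T_{A'}T_A$, and for $J\subset[0,1)^d$,
\begin{equation}\label{eq:Tnorm}
\|T_J\|\lesssim l(J),\qquad\|T_J^{-1}\|\lesssim l(J)^{-k}.
\end{equation}
For $1\le l\le k$ put $\pi_{l,a}x:=((\tau_ax)_1,\dots,(\tau_ax)_l)$.

All random variables take finitely many values. We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information.
\emph{Entropies and the symbol $\log$ are taken to base $K$}, where $K$ is a large integer.
Besides the chain rule and the monotonicity of entropy under conditioning, we use two facts.
First, if $Y$ determines $Y'$ up to $C$ choices, then $\Ent(Y'\mid Y)\le\log C$.
Second, for every weight $w\ge0$,
\begin{equation}\label{eq:Gibbs}
\E\log w(Y)+\Ent(Y)\le\log\sum_yw(y),
\end{equation}
with equality if the law of $Y$ is proportional to $w$.

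\section{Applications to Diophantine systems}\label{sec:applications}

Suppose that $P_1,\dots,P_n$ have integer coefficients. For $s\ge1$, let $\cJ_s(X)$ count the tuples $w_1,\dots,w_{2s}\in\Z^d\cap[0,X)^d$ with
\begin{equation}\label{eq:dioph}
\Phi(w_1)+\dots+\Phi(w_s)=\Phi(w_{s+1})+\dots+\Phi(w_{2s}).
\end{equation}
Put $\sigma_s(H,L):=d+(s-1)\dim H+s\dim L-\cK(H,L)$ and $\sigma_s:=\max_{L\le H}\sigma_s(H,L)$.

\begin{corollary}\label{cor:count}
For all $s\ge1$ and $\epsilon>0$ we have $\cJ_s(X)\lesssim_{s,\epsilon}X^{\sigma_s+\epsilon}$.
If $L\le H$ are rational subspaces, then $\cJ_s(X)\gtrsim_{s,H,L}X^{\sigma_s(H,L)}$.
\end{corollary}

Thus the upper bound is sharp whenever the maximum is attained at rational subspaces.
We show in Section~\ref{sec:examples} that this is so for monomial systems and for $d=2$. We do not claim it for every system.

\begin{proof}
For the upper bound we may assume that $\delta=1/X$ is dyadic.
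Let $\phi$ be a Schwartz function with compact Fourier support and $|\phi|\ge1$ on $[0,1]^n$.
Apply \eqref{eq:dec} with $p=q=2s$ to $f_\Box(x)=e(x\cdot\Phi(a_\Box))\phi(x/R)$, where $R$ is a large multiple of $X^k$.
By periodicity, $\|\sum f_\Box\|_{2s}^{2s}\ge R^n\cJ_s(X)$, while $\|f_\Box\|_{2s}^{2s}\sim R^n$.
The bound follows because $2s\Gamma_{2s,2s}(\cF)+d=\sigma_s$.

For the lower bound let $d'=\dim H$ and $d''=\dim L$. Choose independent $v_1,\dots,v_d\in\Z^d$ such that the first $d''$ span $L$ and the first $d'$ span $H$.
Fix an integer point $w_*$ near the center of $[0,X)^d$, and consider
\[
w_i=w_*+w+u_i+z_i,\qquad w_{s+i}=w_*+w+u_i+z_{s+i}\qquad(1\le i\le s).
\]
Here $z_i$, $u_i$ and $w$ are integer combinations, with coefficients of size at most $cX$, of the $v_j$ with $j\le d''$, with $d''<j\le d'$ and with $j>d'$, respectively.
By translation invariance, \eqref{eq:dioph} holds if $\sum_iP(u_i+z_i)=\sum_iP(u_i+z_{s+i})$ for all $P\in\cF|_H$.
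This is automatic for $P\in(\cF|_H)^L$. So it suffices to test a subfamily of $P_1,\dots,P_n$ that gives a basis of $\cF|_H/(\cF|_H)^L$.
The degrees in this subfamily add up to $\cK(H,L)$, so the corresponding vector of sums takes $O(X^{\cK(H,L)})$ values.
By Cauchy--Schwarz, each of the $\gtrsim X^{d-d'+s(d'-d'')}$ choices of $w$ and $(u_i)$ gives $\gtrsim X^{2sd''-\cK(H,L)}$ solutions.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Example: Quadratic forms and the moment curve}\label{sec:quadratic}
Let $k=2$ and $n_2=\dim\cF_2$. In \cite{GOZZ} the exponent is written as
\begin{equation}\label{eq:GOZZ}
\max_{d',n'}\Big(d'\Big(1-\frac1p-\frac1q\Big)-\mathfrak d_{d',n'}\Big(\frac12-\frac1p\Big)-\frac{2(n_2-n')}p\Big),
\end{equation}
where $\mathfrak d_{d',n'}$ is the least number of variables on which an $n'$-dimensional subspace of $\cF_2$ can depend after restriction to a $d'$-dimensional subspace of $\R^d$.
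Given $L\le H$, let $d'=\dim H$, and let $n'$ be the dimension of the space of $Q\in\cF_2$ such that $Q|_H$ is $L$-invariant.
Then $\cK(H,L)=\dim L+2(n_2-n')$ and $\mathfrak d_{d',n'}\le d'-\dim L$, so \eqref{eq:main} is at most \eqref{eq:GOZZ}.
Conversely, for each $(d',n')$ there are $L\le H$ with $\dim H=d'$, $\dim L=d'-\mathfrak d_{d',n'}$ and $\cK(H,L)\le\dim L+2(n_2-n')$. Hence the two expressions agree.

For $d=1$, Corollary~\ref{cor:l2} gives $\Gamma_{2,p}=\max(0,\frac12-\frac{k(k+1)}{2p})$, as in \cite{BDG16}.

\subsection{Example: Arbitrary monomial systems}
Let $\cF$ be a system spanned by monomials $\xi^\alpha$, $\alpha\in\mathcal D$. Thus $\mathcal D\subset\Z_{\ge0}^d$ is any finite down-set containing the unit vectors.

\begin{corollary}\label{cor:monomial}
For a monomial system, the maximum in \eqref{eq:main} is attained at coordinate subspaces.
Consequently $\cJ_s(X)=X^{\sigma_s+o(1)}$ for every $s\ge1$, and
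\[
\sigma_s=\max_{B\subset A\subset\{1,\dots,d\}}\Big(d+(s-1)|A|+s|B|-\sum_{\substack{\alpha\in\mathcal D:\ \supp\alpha\subset A\\ \supp\alpha\cap B\ne\emptyset}}|\alpha|\Big).
\]
\end{corollary}
\begin{proof}
The matrices $g_t=\operatorname{diag}(t,t^2,\dots,t^d)$ preserve $\cF$, so $\cK(g_tH,g_tL)=\cK(H,L)$.
Using bases in echelon form, one sees that $g_tL\le g_tH$ converge to nested coordinate subspaces as $t\to\infty$.
The ranks in \eqref{eq:Krank} cannot increase in the limit. Now apply Corollary~\ref{cor:count}.
\end{proof}

For the surface \eqref{eq:GZKexample} the relevant pairs have $H=\R^2$ and $L=0$, $\R e_2$, $\R^2$, with $\cK(H,L)=0,3,9$. Hence
\[
\Gamma_{p,p}=\max\Big(1-\frac2p,\ \frac32-\frac5p,\ 2-\frac{11}p\Big),\qquad\sigma_s=\max(2s,\ 3s-3,\ 4s-9).
\]

\subsection{Example: Systems in two variables}

\begin{corollary}\label{cor:binary}
Let $d=2$, let $\Phi$ have integer coefficients, and write $\cK=\cK(\cF)$.
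Let $r$ be the largest integer such that $\ell^r\in\cF$ for some real linear form $\ell\ne0$.
Then $\cJ_s(X)=X^{\sigma_s+o(1)}$ for every $s\ge1$, and
\[
\sigma_s=\max\Big(2s,\ 3s-\cK+\frac{r(r+1)}2,\ 4s-\cK\Big).
\]
If $\cF$ is spanned by a binary form $\Psi$ and its derivatives, and $\Psi$ is not a multiple of a power of a linear form, then $\sigma_s=\max(2s,4s-\cK)$.
\end{corollary}

The systems in the last statement were introduced by Prendiville \cite{Pre13}. That statement was known for cubic $\Psi$ \cite{Guo20} and for monomial $\Psi$ \cite{GZK20}.

\begin{proof}
Since $\cK(H,L)\ge\dim L$, the pairs with $\dim H\le1$ contribute at most $2s$.
The three listed terms come from $H=\R^2$ and $L=0,\ \ker\ell,\ \R^2$.
If $\cK\ge r(r+1)$, the middle term is at most the average of the other two, so the maximum is attained at a rational pair.
If $\cK<r(r+1)$, then $\ell$ is unique up to scalars, even among complex linear forms with $\ell^r\in\cF\otimes\mathbb C$. Indeed, two independent ones would force $\dim\cF_j\ge2$ for $1\le j\le r$.
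So $\mathbb C\ell$ is fixed by all field automorphisms of $\mathbb C$, and $\ker\ell$ is rational.
In both cases Corollary~\ref{cor:count} applies.

In the last statement, let $v$ span $\ker\ell$. Then $\partial_v\Psi\ne0$, and differentiating further shows that $\partial_v$ is nonzero on each of $\cF_1,\dots,\cF_k$.
Hence $\cK-r(r+1)/2=\cK(\R^2,\ker\ell)\ge k(k+1)/2$, and so $\cK\ge r(r+1)$.
\end{proof}

\section{Transversality}\label{sec:transversality}

Fix $\cF$ and $2\le p<\infty$. Define
\begin{equation}\label{eq:kappa}
\kappa:=\max_{L\le\R^d}\Big(\frac{\cK(\cF^L)}p-\frac{d-\dim L}2\Big)\ge0,\qquad
\alpha_l:=\frac12\,1_{l=1}+\frac1p\,1_{l<k}\quad(1\le l\le k).
\end{equation}
The weights are chosen so that, for all $v\in\R^k$,
\begin{equation}\label{eq:weights}
\frac kp\sum_{j=1}^kv_j-\sum_{l=1}^k\alpha_l\sum_{j\le l}v_j=\frac1p\sum_{j=1}^kjv_j-\frac{v_1}2,
\qquad\text{and}\qquad
\sum_{l=1}^k\alpha_l-\frac kp=\frac12-\frac1p.
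\end{equation}
The aim of this section is the following Brascamp--Lieb inequality.

\begin{proposition}\label{prop:BL}
For every $\epsilon>0$ there are an integer $M\ge1$, a number $\eta>0$ and a finite nonempty set $\cQ$ of normalized polynomials on $(\R^d)^M$ such that the following holds for all large integers $K$.
If $\bz=(\zeta^1,\dots,\zeta^M)\in([0,1]^d)^M$ satisfies $|Q(\bz)|\ge K^{-\eta}$ for all $Q\in\cQ$, then every random variable $Z\in\{0,\dots,K-1\}^n$ satisfies
\begin{equation}\label{eq:BL}
\frac kp\Ent(Z)\le\frac1M\sum_{i=1}^M\sum_{l=1}^k\alpha_l\,\Ent\big(\floor{\pi_{l,\zeta^i}Z}\big)+\kappa+\epsilon.
\end{equation}
\end{proposition}

It matters that the transversality may degenerate like a small power of $K$.
Effective bounds for Brascamp--Lieb constants were obtained by B\'enard and He \cite{BH25}. For our purpose a compactness argument is enough.

\subsection{Osculating spaces at a generic point}
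For $V\le\R^n$ put $r_l(V):=\max_{\xi\in\R^d}\dim\pi_{l,\xi}V$.
The next lemma takes the place of \cite[Lemma 4.6]{GOZZ}.
Its core is the classical fact that the fundamental forms of a variety at a generic point are closed under differentiation; see \cite{GH79}.

\begin{lemma}\label{lem:jets}
For every $V\le\R^n$ we have $\frac kp\dim V-\sum_l\alpha_lr_l(V)\le\kappa$.
\end{lemma}
\begin{proof}
Choose $\xi_0$ such that $\dim\pi_{l,\xi}V=r_l(V)$ for all $l$ and all $\xi$ near $\xi_0$.
Let $V_{l,\xi}$ consist of the polynomials in $V$ whose derivatives of orders $1,\dots,l-1$ vanish at $\xi$.
Let $\cG_l\le\cF_l$ be the space of Taylor terms of degree $l$ at $\xi_0$ of elements of $V_{l,\xi_0}$.
Then $r_l(V)=\sum_{j\le l}\dim\cG_j$ and $r_k(V)=\dim V$. By \eqref{eq:weights}, the quantity to be estimated equals
\begin{equation}\label{eq:G}
\frac1p\sum_jj\dim\cG_j-\frac12\dim\cG_1.
\end{equation}

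We claim that $\partial_v\cG_l\subset\cG_{l-1}$ for $l\ge2$ and $v\in\R^d$.
Let $G\in\cG_l$ come from $P\in V_{l,\xi_0}$.
The spaces $V_{l,\xi}$ are kernels of maps of constant rank near $\xi_0$, so there is a smooth curve $P_t\in V_{l,\xi_0+tv}$ with $P_0=P$.
Let $\dot P\in V$ be its derivative at $t=0$. Differentiating $\partial^\alpha P_t(\xi_0+tv)=0$ gives
\[
\partial^\alpha\dot P(\xi_0)=-\partial^\alpha\partial_vP(\xi_0)\qquad(1\le|\alpha|\le l-1).
\]
The right side vanishes for $|\alpha|\le l-2$. So $\dot P\in V_{l-1,\xi_0}$, and its Taylor term of degree $l-1$ is $-\partial_vG$. This proves the claim.

Let $L$ be the common kernel of the linear forms in $\cG_1$, so that $\dim\cG_1=d-\dim L$.
If $G\in\cG_l$ and $v\in L$, then the claim gives $\partial^\alpha\partial_vG=0$ for $|\alpha|=l-1$, and hence $\partial_vG=0$.
Thus $\cG_l\subset\cF^L$ for all $l$, and \eqref{eq:G} is at most $\kappa$.
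\end{proof}

\subsection{Brascamp--Lieb inequalities for submodular functions}
Let $\cV$ be a finite-dimensional vector space over any field.
A \emph{rank function} on $\cV$ is a real function $\varphi$ on the subspaces of $\cV$ such that $\varphi(0)=0$ and
\begin{gather*}
0\le\varphi(W')-\varphi(W)\le\dim W'-\dim W\qquad\text{for }W\le W',\\
\varphi(W+W')+\varphi(W\cap W')\le\varphi(W)+\varphi(W')\qquad\text{for all }W,W'.
\end{gather*}
The following lemma is proved by splitting along critical subspaces, as in \cite{BCCT08,BCCT10,Mal22}.

\begin{lemma}\label{lem:abstractBL}
Let $\varphi$ be a rank function on $\cV$, let $W_1,\dots,W_m\le\cV$, and let $a\in[0,\infty)^m$. Then
\begin{equation}\label{eq:abstractBL}
\varphi(\cV)-\sum_ia_i\varphi(W_i)\le\max_{U\le\cV}\psi_a(U),
\end{equation}
where $\psi_a(U):=\dim(\cV/U)-\sum_ia_i\dim((W_i+U)/U)$.
\end{lemma}
\begin{proof}
We induct on $\nu=\dim\cV$. We may discard the $W_i$ that are zero, and the claim is clear if none remain.
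Call the left side $\Lambda(a)$. Let $\Omega$ be the set of $a$ for which \eqref{eq:abstractBL} fails, and suppose that $\Omega\ne\emptyset$.

Assume that, for some $a$, the maximum is attained at a subspace $U\ne0,\cV$. By submodularity,
\[
\Lambda(a)\le\Big[\varphi(U)-\sum_ia_i\varphi(W_i\cap U)\Big]+\Big[\varphi(\cV)-\varphi(U)-\sum_ia_i\big(\varphi(W_i+U)-\varphi(U)\big)\Big].
\]
By induction in $U$, the first bracket is at most $\max_{U'\le U}(\psi_a(U')-\psi_a(U))=0$.
By induction in $\cV/U$, with the rank function $\varphi-\varphi(U)$, the second is at most $\max_{U'\ge U}\psi_a(U')$.
So $a\notin\Omega$. Since $\psi_a(\cV)=0$, we conclude that
\begin{equation}\label{eq:trivialmax}
\max_U\psi_a(U)=\max(\psi_a(0),0)\qquad\text{for }a\in\Omega.
\end{equation}
Both sides are continuous in $a$, so this also holds on the closure of $\Omega$.
Hence $\Omega$ is open and closed in the convex set $\Omega_0=\{a:\Lambda(a)>\max(\psi_a(0),0)\}$, and therefore $\Omega=\Omega_0$.

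Relabel so that $r=\varphi(W_1)/\dim W_1\in[0,1]$ is the least of the ratios $\varphi(W_i)/\dim W_i$.
Take $a\in\Omega$ and put $t=\sum_ia_i\dim W_i$. Then
\[
\varphi(\cV)>rt+\max(\nu-t,0)\ge r\nu.
\]
For $a^*=(\nu/\dim W_1,0,\dots,0)$ we have $\psi_{a^*}(0)=0$ and $\Lambda(a^*)=\varphi(\cV)-r\nu>0$, so $a^*\in\Omega_0=\Omega$.
Now \eqref{eq:trivialmax} gives $\dim(\cV/W_1)=\psi_{a^*}(W_1)\le0$. Thus $W_1=\cV$ and $\varphi(\cV)=r\nu$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:BL}}
Let $M_0=\binom{nk+d}d$ and choose $M>\epsilon^{-1}nM_0\sum_l\alpha_l$.
Let $z=(z^1,\dots,z^M)$ be a tuple of $Md$ indeterminates, and let $\mathbb F=\R(z)$. We first show that every subspace $V\le\mathbb F^n$ satisfies
\begin{equation}\label{eq:generic}
\frac kp\dim V-\frac1M\sum_{i,l}\alpha_l\dim\pi_{l,z^i}V<\kappa+\epsilon.
\end{equation}
Let $C(z)$ be a polynomial matrix whose columns are a basis of $V$. Let $r_l$ be the rank of $\pi_{l,\xi}C(z)$ over $\mathbb F(\xi)$, where $\xi$ is a further $d$-tuple of indeterminates.
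A nonzero minor of order $r_l$ is a polynomial in $\xi$ over $\mathbb F$ of degree at most $nk$.
It vanishes at fewer than $M_0$ of the points $z^i$. Indeed, for any $M_0$ indices $i$, the square matrix $((z^i)^\alpha)_{i,\,|\alpha|\le nk}$ is invertible, since the terms of its determinant are distinct monomials.
So $\dim\pi_{l,z^i}V\ge r_l$ with fewer than $M_0$ exceptions $i$.
Next, specialize $z$ to a real point at which $C$ has full rank. This gives $V_0\le\R^n$ with $\dim V_0=\dim V$ and $r_l(V_0)\le r_l$.
By Lemma~\ref{lem:jets}, $\frac kp\dim V-\sum_l\alpha_lr_l\le\kappa$. Now \eqref{eq:generic} follows from the choice of $M$.

Suppose that the proposition fails for this $M$.
Then for every finite nonempty set $\cQ$ of normalized polynomials and every integer $j\ge2$, there are $K\ge j$, $\bz$ and $Z$ that violate \eqref{eq:BL}, with $|Q(\bz)|\ge K^{-1/j}$ for $Q\in\cQ$.
Order the pairs $(\cQ,j)$ by inclusion and size. This gives a net along which $K\to\infty$ and $|Q(\bz)|=K^{o(1)}$ for each nonzero polynomial $Q$.
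For each matrix $B$ over $\R[z]$ with $n$ columns, the numbers $\Ent(\floor{B(\bz)Z})$ are bounded.
By Tychonoff's theorem we may pass to a subnet along which all the limits
\[
\varphi(B):=\lim\Ent\big(\floor{B(\bz)Z}\big)
\]
exist.

Suppose that the rows of $B'$ lie in the row space of $B$ over $\mathbb F$. Then $QB'=B''B$ for a nonzero polynomial $Q$ and a polynomial matrix $B''$.
So $\floor{B(\bz)Z}$ determines $\floor{B'(\bz)Z}$ up to $K^{o(1)}$ choices, and $\varphi(B')\le\varphi(B)$.
Hence $\varphi$ depends only on the row space, and it is a monotone function on the subspaces of $\cV=(\mathbb F^n)^*$.
Adding a row increases $\varphi$ by at most $1$, since the new coordinate takes $O(K)$ values.
Submodularity follows from $\Ent(Y,Y',Y_0)+\Ent(Y_0)\le\Ent(Y,Y_0)+\Ent(Y',Y_0)$, where $Y,Y',Y_0$ correspond to matrices with row spaces $W$, $W'$ and $W\cap W'$.
So $\varphi$ is a rank function.

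Let $W_{l,i}$ be the row space of $\pi_{l,z^i}$. The failure of \eqref{eq:BL} gives
\[
\frac kp\varphi(\cV)-\frac1M\sum_{i,l}\alpha_l\varphi(W_{l,i})\ge\kappa+\epsilon.
\]
If $V\le\mathbb F^n$ is the annihilator of $U\le\cV$, then $\dim(\cV/U)=\dim V$ and $\dim((W_{l,i}+U)/U)=\dim\pi_{l,z^i}V$.
So the last display contradicts Lemma~\ref{lem:abstractBL} and \eqref{eq:generic}. \qed

\section{Entropy across scales}\label{sec:entropy}

\subsection{The entropy inequality}
We use a quantitative variant of the $\theta$-uniform sets of \cite{GOZZ}.

\begin{definition}
A finite measure $\mu$ on $[0,1]^d$ is \emph{$(D,\theta,\rho)$-uniform} if
\[
\mu\{|P|\le\rho\}\le\theta\,\mu([0,1]^d)
\]
for every normalized polynomial $P$ of degree at most $D$.
\end{definition}

The zero measure is uniform. Positive multiples and convergent sums of uniform measures are uniform.

Let $K$ be a power of $2$. Let $x\in\R^n$ and $J_N\in\cP(K^{-N})$ be random, with any joint law.
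For $0\le b\le N$ let $J_b\in\cP(K^{-b})$ be the cube containing $J_N$. Put
\[
\xi:=a_{J_N},\qquad\zeta_b:=A_{J_b}^{-1}(a_{J_{b+1}}),\qquad y:=\tau_\xi x.
\]
Thus $\zeta_b$ is the position of $J_{b+1}$ inside $J_b$, and $\xi$ determines all $J_b$ and $\zeta_b$. For $\lambda\in\Z^k$ define
\begin{equation}\label{eq:h}
Y_\lambda:=\big(\floor{K^{-\lambda_j}y_j}\big)_{j=1}^k,\qquad h(\lambda):=\Ent(Y_\lambda\mid\xi).
\end{equation}
For a function $F$ on $\Z^k$ write $\Delta_jF(\lambda):=F(\lambda)-F(\lambda+e_j)$. Finally, put
\[
\bt:=(1,2,\dots,k),\qquad\one:=(1,\dots,1),\qquad\one_{>l}:=\sum_{j>l}e_j.
\]

\begin{proposition}\label{prop:entropy}
For every $\epsilon>0$ there are integers $D,N\ge1$ and $m\ge k$, and a number $\theta\in(0,1)$, such that the following holds for all small dyadic $\rho$, with $K=\rho^{-m}$.
Suppose that for each $b<N$ the conditional law of $\zeta_b$ given $(x,J_b)$ is almost surely $(D,\theta,\rho)$-uniform. Then
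\begin{equation}\label{eq:entropy}
\frac{h(0)-h(N\bt)}p-\frac12\sum_{b=0}^{N-1}\Delta_1h(b\bt)\le N(\kappa+\epsilon)+\Big(\frac12-\frac1p\Big)\Inf(x;\xi).
\end{equation}
\end{proposition}

Note that $\Delta_jh(\lambda)$ is the entropy of $\floor{K^{-\lambda_j}y_j}$ given $Y_{\lambda+e_j}$ and $\xi$. Increasing $\lambda_i$ for $i\ne j$ coarsens the conditioning. Therefore
\begin{equation}\label{eq:submod}
0\le\Delta_jh\le n,\qquad\text{and $\Delta_jh(\lambda)$ is nondecreasing in $\lambda_i$ for $i\ne j$.}
\end{equation}

\subsection{Submodular functions with two symmetries}

\begin{lemma}\label{lem:affine}
Let $F\colon\Z^k\to\R$ and $\nu>0$. Suppose that $\Delta_jF(\lambda)$ is nondecreasing in $\lambda_i$ whenever $i\ne j$. Suppose also that $|\Delta_jF(\lambda+v)-\Delta_jF(\lambda)|\le\nu$ for all $j$, all $\lambda$, and $v\in\{\one,\bt\}$.
Then
\[
|\Delta_jF(\lambda+e_i)-\Delta_jF(\lambda)|\lesssim_k\nu\qquad\text{for all }i,j,\lambda.
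\]
\end{lemma}
\begin{proof}
Write $\partial_uF(\lambda)=F(\lambda+u)-F(\lambda)$. For $i\ne j$ put $w_{ij}=w_{ji}=-\partial_{e_i}\partial_{e_j}F\ge0$.
Let $u,u'\in\Z^k_{\ge0}$ have disjoint supports, with $i\in\supp u$ and $j\in\supp u'$. Breaking $u$ and $u'$ into unit steps, starting with $e_i$ and $e_j$, we get
\begin{equation}\label{eq:mixed}
-\partial_u\partial_{u'}F(\lambda)\ge w_{ij}(\lambda)\ge0.
\end{equation}
For $1\le l<k$ let $u_l=(1,2,\dots,l,0,\dots,0)$ and $u_l'=\bt-u_l$.
Each function $\partial_{u_r}F$ changes by $O(\nu)$ under a shift by $\bt$ or by $\one$. Since $\lambda+u_l=(\lambda-u_l')+\bt$, it follows that
\[
\partial_{u_l}\partial_{u_r}F(\lambda)=-\partial_{u_l'}\partial_{u_r}F(\lambda-u_l')+O(\nu).
\]
For $r\le l$ the supports of $u_r$ and $u'_l$ are disjoint. By \eqref{eq:mixed}, and because the left side is symmetric in $r$ and $l$,
\begin{align}
\partial_{u_r}\partial_{u_l}F(\lambda)&\ge-O(\nu)&&\text{for all }r,l<k,\label{eq:step1}\\
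\partial_{u_l}\partial_{u_l}F(\lambda)&\ge w_{ij}(\lambda-u_l')-O(\nu)&&\text{for }i\le l<j.\label{eq:step2}
\end{align}
Now we use the identity
\[
k!\,\one-(k-1)!\,\bt=\sum_{r=1}^{k-1}\frac{k!}{r(r+1)}\,u_r,
\]
in which the coefficients on the right are positive integers.
By the expression on the left, $\partial_{u_l}F$ changes by $O(\nu)$ when $\lambda$ is shifted by this vector.
Perform the same shift in steps $u_r$, beginning with $u_l$. By \eqref{eq:step1} and \eqref{eq:step2}, the change is at least $w_{ij}(\lambda-u_l')-O(\nu)$ for $i\le l<j$.
Since $\lambda$ and $l$ are arbitrary, $w_{ij}=O(\nu)$ for all $i<j$. This is the claim for $i\ne j$.
The case $i=j$ follows from $e_j=\one-\sum_{i\ne j}e_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:entropy}}
Let $\epsilon<1$. It suffices to prove \eqref{eq:entropy} with $O(\epsilon)$ in place of $\epsilon$.
Take $M,\eta,\cQ$ from Proposition~\ref{prop:BL}. Let $D\ge1$ bound the degrees of the elements of $\cQ$, and set
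\[
\theta=\frac{\epsilon}{M|\cQ|},\qquad m=\max(k,\lceil M/\eta\rceil),\qquad S=\lceil M/\epsilon\rceil,\qquad N=S^2.
\]
In this proof, constants in $O(\cdot)$ depend only on $\Phi$. Terms $o(1)$ tend to $0$ as $K\to\infty$, uniformly in the law of $(x,J_N)$.

For $0\le b\le N$ and $s\ge0$ put
\[
X_{b,s}:=\floor{K^{-s}T_{J_b}x},\qquad Z_{b,s}:=X_{b,s}-KX_{b,s+1}\in\{0,\dots,K-1\}^n,\qquad\cB_{b,s}:=(J_b,X_{b,s+1}).
\]
These are functions of $(x,J_b)$. The pair $(Z_{b,s},\cB_{b,s})$ carries the same information as $(J_b,X_{b,s})$.
In Steps 1 and 2 we take $b<N$ and abbreviate $Z=Z_{b,s}$, $\cB=\cB_{b,s}$ and $\lambda=b\bt+s\one$.

\medskip\noindent\emph{Step 1: the Brascamp--Lieb inequality.}
Let $\bz=(\zeta^1,\dots,\zeta^M)$ consist of copies of $\zeta_b$ that are conditionally independent given $(x,J_b)$. We use the same $\bz$ for all $s$.

Condition on $(x,J_b)$ and let $Q\in\cQ$.
Suppose that $Q(\zeta^1,\dots,\zeta^i,\cdot)$ has norm at least $\rho^i$. View it as a polynomial in the last $M-i-1$ groups of variables. One of its coefficients is then a polynomial in the $(i+1)$-st group with norm at least $\rho^i$.
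By uniformity, $Q(\zeta^1,\dots,\zeta^{i+1},\cdot)$ has norm at least $\rho^{i+1}$, except with probability at most $\theta$.
So, outside an event of probability at most $|\cQ|M\theta=\epsilon$, we have $|Q(\bz)|\ge\rho^M\ge K^{-\eta}$ for all $Q\in\cQ$.

Outside this event, apply \eqref{eq:BL} to the conditional law of $Z$ given $(\cB,\bz)$. On the event, bound its entropy by $n$.
Average, and in the $i$-th term on the right drop the conditioning on the $\zeta^{i'}$ with $i'\ne i$.
Since $(x,J_b,\zeta^i)$ has the same law as $(x,J_b,\zeta_b)$, we obtain
\begin{equation}\label{eq:BLapplied}
\frac kp\Ent(Z\mid\cB)\le\sum_l\alpha_l\Ent\big(\floor{\pi_{l,\zeta_b}Z}\mid\cB,\zeta_b\big)+\kappa+O(\epsilon)+\frac kp\iota'_{b,s},
\end{equation}
where
\[
\iota'_{b,s}:=\Inf(Z;\bz\mid\cB)=\Ent(\bz\mid J_b,X_{b,s+1})-\Ent(\bz\mid J_b,X_{b,s}).
\]
These terms telescope in $s$, and $\bz$ takes at most $K^{Md}$ values. Hence
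\begin{equation}\label{eq:iota'}
\frac1S\sum_{s=0}^{S-1}\iota'_{b,s}\le\frac{Md}S=O(\epsilon).
\end{equation}
This plays the role of Guth's passage from Loomis--Whitney to multilinear Kakeya \cite{Gut15}.

\medskip\noindent\emph{Step 2: comparison with $h$.}
Let $\xi'=A_{J_b}^{-1}\xi\in[0,1]^d$. Since $A_{J_b}(\xi'+\cdot)=\xi+K^{-b}(\cdot)$, we have
\begin{equation}\label{eq:Xy}
\tau_{\xi'}\big(K^{-s}T_{J_b}x\big)=\big(K^{-\lambda_j}y_j\big)_{j=1}^k.
\end{equation}
The matrices $\tau_{\xi'}^{\pm1}$ are bounded. So, given $\xi$, each of $X_{b,s}$ and $Y_\lambda$ determines the other up to $O(1)$ choices. The same holds for $X_{b,s+1}$ and $Y_{\lambda+\one}$.
With $\iota_{b,s}:=\Inf(Z;\xi\mid\cB)$, it follows that
\begin{equation}\label{eq:full}
\Ent(Z\mid\cB)=\iota_{b,s}+\Ent(Z\mid\cB,\xi)=\iota_{b,s}+h(\lambda)-h(\lambda+\one)+o(1).
\end{equation}
Next, $|\xi'-\zeta_b|\lesssim1/K$ and $|Z|\lesssim K$. By \eqref{eq:Xy},
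\[
\pi_{l,\zeta_b}Z=\pi_{l,\xi'}Z+O(1)=\big(K^{-\lambda_j}y_j\big)_{j\le l}-K\pi_{l,\xi'}X_{b,s+1}+O(1).
\]
Thus, given $\xi$, the variable $Y_{\lambda+\one_{>l}}$ determines first $X_{b,s+1}$ and then $\floor{\pi_{l,\zeta_b}Z}$ up to $O(1)$ choices. Therefore
\[
\Ent\big(\floor{\pi_{l,\zeta_b}Z}\mid\cB,\xi\big)\le h(\lambda+\one_{>l})-h(\lambda+\one)+o(1).
\]
Since $\zeta_b$ is a function of $\xi$, we also have $\Inf(\floor{\pi_{l,\zeta_b}Z};\xi\mid\cB,\zeta_b)\le\Inf(Z;\xi\mid\cB,\zeta_b)\le\iota_{b,s}$. Adding the two bounds gives
\begin{equation}\label{eq:proj}
\Ent\big(\floor{\pi_{l,\zeta_b}Z}\mid\cB,\zeta_b\big)\le\iota_{b,s}+h(\lambda+\one_{>l})-h(\lambda+\one)+o(1).
\end{equation}
Insert \eqref{eq:full} and \eqref{eq:proj} into \eqref{eq:BLapplied}, and use the second identity in \eqref{eq:weights}. For large $K$ we get
\begin{multline}\label{eq:local}
\frac kp\big(h(\lambda)-h(\lambda+\one)\big)-\sum_l\alpha_l\big(h(\lambda+\one_{>l})-h(\lambda+\one)\big)\\
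\le\kappa+\Big(\frac12-\frac1p\Big)\iota_{b,s}+\frac kp\iota'_{b,s}+O(\epsilon).
\end{multline}

\medskip\noindent\emph{Step 3: the information terms.}
Let $R_{b,s}=\Ent(\xi\mid J_b,X_{b,s})$, so that $\iota_{b,s}=R_{b,s+1}-R_{b,s}$.
We have $T_{J_{b+1}}=T_WT_{J_b}$ with $W=A_{J_b}^{-1}J_{b+1}$, and $\|T_W\|\lesssim1/K$. So $(J_{b+1},X_{b,s+1})$ determines $X_{b+1,s}$ up to $O(1)$ choices. Hence
\[
R_{b,s+1}\le\Ent(J_{b+1}\mid J_b)+\Ent(\xi\mid J_{b+1},X_{b,s+1})\le\Ent(J_{b+1}\mid J_b)+R_{b+1,s}+o(1).
\]
Sum over $b$. Since $R_{N,s}=0$ and $R_{0,s}\ge\Ent(\xi\mid x)$, we get, for every $s$,
\begin{equation}\label{eq:iota}
\sum_{b=0}^{N-1}\iota_{b,s}\le\Ent(\xi)-R_{0,s}+o(1)\le\Inf(x;\xi)+o(1).
\end{equation}

\medskip\noindent\emph{Step 4: averaging.}
For $\mu\in\Z^k$ define
\[
F(\mu):=\frac1{NS}\sum_{b=0}^{N-1}\sum_{s=0}^{S-1}h(\mu+b\bt+s\one),\qquad v_j:=\Delta_jF(0).
\]
By \eqref{eq:submod} and telescoping, $F$ satisfies the hypotheses of Lemma~\ref{lem:affine} with $\nu=n/S=O(\epsilon)$. Consequently
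\begin{equation}\label{eq:linear}
F(\mu)=F(0)-\sum_jv_j\mu_j+O(\epsilon)\qquad\text{for }\mu\in\{0,\dots,k\}^k.
\end{equation}
Average \eqref{eq:local} over $b<N$ and $s<S$. By \eqref{eq:iota'}, \eqref{eq:iota}, \eqref{eq:linear} and the first identity in \eqref{eq:weights},
\begin{equation}\label{eq:slopes}
\frac1p\sum_jjv_j-\frac{v_1}2\le\kappa+\Big(\frac12-\frac1p\Big)\frac{\Inf(x;\xi)}N+O(\epsilon).
\end{equation}
It remains to identify the left side. Since $0\le\Delta_jh\le n$ and $S/N\le\epsilon$,
\[
\sum_jjv_j=F(0)-F(\bt)+O(\epsilon)=\frac{h(0)-h(N\bt)}N+O(\epsilon).
\]
Moreover, $b\bt+s\one\le(b+s)\bt$ in every coordinate, with equality in the first. So \eqref{eq:submod} gives
\[
v_1\le\frac1{NS}\sum_{b,s}\Delta_1h((b+s)\bt)\le\frac1N\sum_{b=0}^{N-1}\Delta_1h(b\bt)+O(\epsilon).
\]
Substituting the last two displays into \eqref{eq:slopes} proves \eqref{eq:entropy}. \qed

\section{Upper bounds in Theorem~\ref{thm:main}}\label{sec:upper}

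\subsection{Rescaling}
Write $\Gamma=\Gamma_{q,p}(\cF)$; clearly $0\le\Gamma\le d$.
We call $f\in L^p(\R^n)$ \emph{$R$-adapted} to a cube $J$ if $\supp\widehat f\subset\cA_J(B(0,R))$, where $R\ge1$.
By \eqref{eq:Tnorm}, the Fourier support is then within $O(Rl(J))$ of $\Phi(a_J)$.

\emph{Rescaling by $J$} means passing from $f$ to the function $\tilde f$ given by $f(x)=e(x\cdot\Phi(a_J))\tilde f(T_Jx)$.
It multiplies all $L^p$ norms by the same factor and applies $\cA_J^{-1}$ to Fourier supports.
Since $\cA_{A_JW}=\cA_J\cA_W$, it turns functions $R$-adapted to $A_JW$ into functions $R$-adapted to $W$.
In particular, a function $R$-adapted to a subcube of $J$ is $O(R)$-adapted to $J$.

\begin{lemma}\label{lem:rescale}
Let $2\le p<\infty$, $2\le q\le\infty$ and $\epsilon>0$. Let $J\subset[0,1)^d$ be a dyadic cube, and let $f_I$ be $R$-adapted to $I$ for $I\in\cP(J,\rho)$. Then
\[
\Big\|\sum_If_I\Big\|_p\lesssim_{R,\epsilon}(l(J)/\rho)^{\Gamma+\epsilon}\Big(\sum_I\|f_I\|_p^q\Big)^{1/q}.
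\]
In particular, $\Gamma$ does not depend on $\cU$ or on the choice of bases.
\end{lemma}
\begin{proof}
We may assume that $J=[0,1)^d$. There is a dyadic $C=C(R)$ such that $\supp\widehat{f_I}\subset\cU_{I^*}$ whenever $I\subset I^*$ and $l(I^*)=Cl(I)$. This is seen by rescaling by $I^*$.
Apply \eqref{eq:dec} at scale $C\rho$, and then the triangle inequality inside each $I^*$. If $C\rho>1$, the triangle inequality suffices.
\end{proof}

For the rest of this section let $2\le q\le p<\infty$, and let $\gamma\ge0$ be the right side of \eqref{eq:main}.
We prove $\Gamma\le\gamma$ by induction on $d$. We assume the result in dimension $d-1$ (nothing is assumed if $d=1$), and we suppose for a contradiction that
\begin{equation}\label{eq:contra}
\Gamma>\gamma.
\end{equation}

\subsection{Lower dimensional contributions}
The first lemma combines the compactness argument of \cite[Theorem 5.2]{GOZZ} with an iteration in the manner of Pramanik and Seeger \cite{PS07}.

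\begin{lemma}\label{lem:hyperplane}
Let $\cW\subset\cP(\rho)$ consist of cubes contained in the $R\rho$-neighborhood of an affine hyperplane, and let $f_I$ be $R$-adapted to $I\in\cW$. Then, uniformly in the hyperplane,
\[
\Big\|\sum_{I\in\cW}f_I\Big\|_p\lesssim_{R,\epsilon}\rho^{-\gamma-\epsilon}\Big(\sum_{I\in\cW}\|f_I\|_p^q\Big)^{1/q}.
\]
\end{lemma}
\begin{proof}
If $d=1$, then $|\cW|\lesssim R$ and there is nothing to prove. Let $d\ge2$.
We claim that for every affine hyperplane $H$ there are a dyadic $\sigma\le1/2$ and $\nu\in(0,1)$ such that
\begin{equation}\label{eq:onescale}
\Big\|\sum_{W\in\cP(\sigma)}g_W\Big\|_p\le\sigma^{-\gamma-\epsilon}\Big(\sum_W\|g_W\|_p^q\Big)^{1/q}
\quad\text{if }\supp\widehat{g_W}\subset\cN_\nu\big(\Phi(W\cap\cN_\nu(H))\big).
\end{equation}
After permuting coordinates, $H$ is the image of $G(\xi')=(\xi',\ell(\xi'))$, where $\ell$ is affine with partial derivatives of size at most $1$.
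The space $\cF'=\{P\circ G:P\in\cF\}$ is a system on $\R^{d-1}$, with associated objects $\Phi'$, $n'$, $\cU'$.
By translation invariance, $\cF'$ is the restriction of $\cF$ to the linear hyperplane parallel to $H$, written in linear coordinates. So $\Gamma_{q,p}(\cF')\le\gamma$ by the induction hypothesis.
There are a surjective linear map $\Pi\colon\R^n\to\R^{n'}$ and a vector $\omega_0$ with $\Pi\Phi(G\xi')=\Phi'(\xi')+\omega_0$.

Let $W'$ be the projection of $W$ to the first $d-1$ coordinates.
If $\nu$ is small in terms of $\sigma$ and $H$, then for every $x$ the function $x'\mapsto g_W(x+\Pi^*x')$ has Fourier support in $\omega_0+\cU'_{W'}$.
Also, only $O(1)$ cubes $W$ with $g_W\ne0$ have the same projection.
Apply decoupling for $\cF'$ on each slice, integrate over the slices, and use Minkowski's inequality and $q\le p$.
This gives \eqref{eq:onescale} with the constant $C_{H,\epsilon}\sigma^{-\gamma-\epsilon/2}$. The claim follows by choosing first $\sigma$ and then $\nu$ small.

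The same $\sigma$ works, with $\nu/2$, for all hyperplanes near $H$. The hyperplanes that meet $[-1,2]^d$ form a compact set, and for the others \eqref{eq:onescale} is vacuous.
So we may take $\nu$ independent of $H$, and $\sigma\ge\sigma_0>0$.

For a dyadic cube $J$ let $f_J=\sum_{I\in\cW,\,I\subset J}f_I$. Take $C$ large in terms of $R,\nu,\sigma_0$.
If $l(J)\ge C\rho$, then \eqref{eq:onescale} applies after rescaling by $J$. It gives, for some $\sigma\in[\sigma_0,1/2]$,
\[
\|f_J\|_p\le\sigma^{-\gamma-\epsilon}\Big(\sum_{J'\in\cP(J,\sigma l(J))}\|f_{J'}\|_p^q\Big)^{1/q}.
\]
If $\rho\le l(J)<C\rho$, we use the triangle inequality. By induction on $l(J)$, we obtain $\|f_J\|_p\le C^d(l(J)/\rho)^{\gamma+\epsilon}(\sum_{I\subset J}\|f_I\|_p^q)^{1/q}$ for all $J$.
\end{proof}

Near a variety we need only a small power saving over $\Gamma$.

\begin{lemma}\label{lem:sublevel}
Let $D\ge1$ and $\beta:=4^{-D}(\Gamma-\gamma)/2$. Let $P$ be normalized of degree at most $D$. Let $\cW\subset\cP(\rho)$ consist of cubes that meet $\{|P|\le\rho\}$, and let $f_I$ be $R$-adapted to $I\in\cW$. Then
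\[
\Big\|\sum_{I\in\cW}f_I\Big\|_p\lesssim_{D,R}\rho^{-\Gamma+\beta}\Big(\sum_{I\in\cW}\|f_I\|_p^q\Big)^{1/q}.
\]
\end{lemma}
\begin{proof}
We may assume that $\rho$ is small. Put $\rho_j=\rho^{4^{-j}}$, and pick $\xi_I\in I$ with $|P(\xi_I)|\le\rho_0$.
Some derivative of $P$ of order at most $D$ has size $\gtrsim_D1$ at $\xi_I$.
So there is a least $j<D$ such that a derivative of order $j+1$ exceeds $\rho_{j+1}$ in size at $\xi_I$. For some $Q=\partial^\alpha P$ with $|\alpha|=j$ we then have
\[
|Q(\xi_I)|\le\rho_{j+1}^4,\qquad|\nabla Q(\xi_I)|\ge\rho_{j+1}.
\]
After splitting $\cW$ into $O_D(1)$ parts, we may assume that $\alpha$ is the same for all $I$.
Let $t\in[\rho_{j+1},2\rho_{j+1})$ be dyadic, so that $t^3\ge\rho$.
If $\xi_I$ and $\xi_{I'}$ lie in one cube of $\cP(t^2)$, then Taylor's formula gives $|\nabla Q(\xi_I)\cdot(\xi_{I'}-\xi_I)|\lesssim t^4$.
So inside each such cube, the members of $\cW$ lie within $O(t^3)$ of a hyperplane.

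Decouple from scale $1$ to $t^2$ by Lemma~\ref{lem:rescale}, from $t^2$ to $t^3$ by Lemma~\ref{lem:hyperplane} and rescaling, and from $t^3$ to $\rho$ by Lemma~\ref{lem:rescale}.
The total cost is $O_\epsilon(\rho^{-\Gamma-\epsilon}t^{\Gamma-\gamma})$, and $t^{\Gamma-\gamma}\lesssim\rho^{2\beta}$. Take $\epsilon=\beta$.
\end{proof}

\subsection{Broad-narrow analysis at one scale}
For $E\ge n+1$ define the local $L^2$ mass
\[
\cE_J^Ef(x):=\int_{\R^n}|f(x+T_J^{-1}u)|^2(1+|u|)^{-E}\,du.
\]
We omit $J$ when it is the unit cube. This definition is compatible with rescaling. We have
\begin{equation}\label{eq:envelope}
\cE_J^Ef(x)\le(1+|T_J(x-x')|)^E\,\cE_J^Ef(x'),\qquad\|\cE_J^Ef\|_{p/2}\lesssim\|f\|_p^2,\qquad|f|^2\lesssim_{R,E}\cE_J^Ef,
\end{equation}
the last for $f$ that is $R$-adapted to $J$.
The first bound follows from a change of variables, and the second from Minkowski's inequality. For the third, write the rescaled function as its convolution with a fixed Schwartz function and use Cauchy--Schwarz.

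The selection procedure in the next proof follows \cite[Proposition 5.6]{GOZZ}.

\begin{lemma}\label{lem:prune}
Fix $D,\theta,R$, an integer $m\ge k$, and $E\ge n+1$. Implicit constants may depend on these.
Let $\rho\le1/2$ be dyadic, let $K=\rho^{-m}$, and let $f_W$ be $R$-adapted to $W$ for $W\in\cP(1/K)$.
Then there are a function $g$ that is $O(1)$-adapted to $[0,1)^d$, and functions $\omega_W\colon\R^n\to[0,\infty)$, such that for all $x\in\R^n$:
\begin{enumerate}
\item[(a)] $\|g-\sum_Wf_W\|_p\lesssim K^\Gamma\rho^{\beta/2}(\sum_W\|f_W\|_p^q)^{1/q}$;
\item[(b)] $\omega_W(x)\lesssim\cE^E_Wf_W(x)$;
\item[(c)] the measure that puts mass $\omega_W(x)$ at each point $a_W$ is $(D,\theta,\rho)$-uniform;
\item[(d)] $K^{-d}\int_{[-K,K]^d}\cE^{E+2n+2}g(x+z)\,dz\lesssim\sum_W\omega_W(x)$, where $z\in\cF_1=\R^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\langle u\rangle=1+|u|/K$. For $c\in K\Z^n$ put $\mu_c(W)=\cE_W^Ef_W(c)$. By \eqref{eq:Tnorm} and \eqref{eq:envelope},
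\begin{equation}\label{eq:mu}
|f_W(x)|^2\lesssim\langle x-c\rangle^E\mu_c(W),\qquad\mu_c(W)\lesssim\langle x-c\rangle^E\cE_W^Ef_W(x).
\end{equation}
For each $c$ we run the following procedure, starting with all cubes of $\cP(\rho)$.
Consider the measure that puts mass $\mu_c(W)$ at $a_W$ for each $W$ contained in a remaining cube.
If it is uniform, stop. Let $\cT_c$ be the set of these $W$, and let $\cR_c=\emptyset$.
Otherwise choose a polynomial $P$ that violates uniformity, and remove all remaining cubes that meet $\{|P|\le\rho\}$.
Let $\cI_{c,i}\subset\cP(\rho)$ be the family removed in round $i$; it is empty if there is no such round.
Each round multiplies the total mass by at most $1-\theta$.
If $i_0=\lceil2d\theta^{-1}\ln K\rceil$ rounds have been performed, stop. In that case let $\cR_c$ be the set of remaining $W$, and let $\cT_c=\emptyset$.
In both cases
\begin{equation}\label{eq:remainder}
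\sum_{W\in\cR_c}\mu_c(W)\le K^{-2d}\sum_W\mu_c(W).
\end{equation}

Let $\phi$ be a real Schwartz function with $\supp\widehat\phi\subset B(0,1/4)$ and $\int\phi^2=1$. Put $\phi_c(x)=\phi((x-c)/K)$. By Poisson summation, $\sum_c\phi_c^2=1$. Define
\[
g:=\sum_c\phi_c^2\sum_{W\in\cT_c}f_W,\qquad\omega_W(x):=\sum_{c:\,W\in\cT_c}\langle x-c\rangle^{-E-n-1}\mu_c(W).
\]
Then $\widehat g$ is supported in a ball $B(0,O(1))$. Property (b) follows from \eqref{eq:mu}. Property (c) holds because the measure in question is a sum of uniform measures.

To prove (a), put $f_I=\sum_{W\subset I}f_W$ for $I\in\cP(\rho)$. Then
\begin{equation}\label{eq:error}
\sum_Wf_W-g=\sum_{i=1}^{i_0}\sum_c\phi_c^2\sum_{I\in\cI_{c,i}}f_I+\sum_c\phi_c^2\sum_{W\in\cR_c}f_W.
\end{equation}
Since $\|T_I^{-1}\|\lesssim\rho^{-k}\le K$, the function $\phi_cf_I$ is $O(1)$-adapted to $I$.
We use H\"older's inequality in $c$, Lemma~\ref{lem:sublevel}, Minkowski's inequality and $\sum_c|\phi_c|^p\le1$. They bound the $L^p$ norm of the $i$-th term in \eqref{eq:error} by a constant times
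\[
\Big(\sum_c\Big\|\sum_{I\in\cI_{c,i}}\phi_cf_I\Big\|_p^p\Big)^{1/p}
\lesssim\rho^{-\Gamma+\beta}\Big(\sum_c\Big(\sum_{I}\|\phi_cf_I\|_p^q\Big)^{p/q}\Big)^{1/p}
\le\rho^{-\Gamma+\beta}\Big(\sum_{I}\|f_I\|_p^q\Big)^{1/q}.
\]
Now apply Lemma~\ref{lem:rescale} to each $f_I$, with $\epsilon=\beta/(4m)$. Since $i_0\lesssim\rho^{-\beta/4}$, the sum over $i$ obeys the bound in (a).
For the last term in \eqref{eq:error}, Cauchy--Schwarz, \eqref{eq:mu} and \eqref{eq:remainder} give
\[
\Big|\sum_{W\in\cR_c}f_W(x)\Big|^2\lesssim\langle x-c\rangle^EK^{-d}\sum_W\mu_c(W)\lesssim\langle x-c\rangle^{2E}\max_W\cE_W^Ef_W(x).
\]
By \eqref{eq:envelope}, that term has $L^p$ norm $\lesssim(\sum_W\|f_W\|_p^p)^{1/p}$. This is acceptable, because $q\le p$ and $K^\Gamma\rho^{\beta/2}\ge1$.

To prove (d), let $\chi$ be a Schwartz function on $\R^d$ with compact Fourier support and $|\chi|\ge1$ on $[-1,1]^d$.
For fixed $x$, the function $z\mapsto\chi(z/K)f_W(x+z)$ on $\R^d$ has Fourier support within $O(1/K)$ of $a_W$. These supports have bounded overlap. By Plancherel's theorem and \eqref{eq:mu},
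\[
K^{-d}\int_{[-K,K]^d}\Big|\sum_{W\in\cT_c}f_W(x+z)\Big|^2dz\lesssim\langle x-c\rangle^E\sum_{W\in\cT_c}\mu_c(W).
\]
We have $|g|^2\le\sum_c\phi_c^2|\sum_{W\in\cT_c}f_W|^2$, and $\phi_c^2(x+z)\lesssim\langle x-c\rangle^{-2E-n-1}$ for $z\in[-K,K]^d$. Hence
\[
K^{-d}\int_{[-K,K]^d}|g(x+z)|^2dz\lesssim\sum_W\omega_W(x).
\]
Replace $x$ by $x+u$, use $\omega_W(x+u)\le(1+|u|)^{E+n+1}\omega_W(x)$, and integrate against $(1+|u|)^{-E-2n-2}\,du$. This gives (d).
\end{proof}

\subsection{A random chain of cubes}
Fix $0<\epsilon<(\Gamma-\gamma)/2$ and $R\ge1$. Take $D,N,m,\theta$ from Proposition~\ref{prop:entropy}. From now on implicit constants may depend on all of these.
Let $\rho$ be small and dyadic, and put $K=\rho^{-m}$ and $\delta=K^{-N}$. Since logarithms are to base $K$, the logarithm of an implicit constant is $o(1)$ as $\rho\to0$.
Let $f_\Box$ be $R$-adapted to $\Box\in\cP(\delta)$, with $\sum_\Box\|f_\Box\|_p^q=1$.

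We define functions $g_J$ for $J\in\cP(K^{-b})$ by downward induction on $b$, starting from $g_\Box=f_\Box$ at $b=N$.
Put
\[
E_b=n+1+(2n+2)(N-b),\qquad G_J:=\cE_J^{E_b}g_J.
\]
For $b<N$ and $J\in\cP(K^{-b})$, rescale by $J$, apply Lemma~\ref{lem:prune} with $E=E_{b+1}$ to the functions $g_{J'}$, $J'\in\cP(J,K^{-b-1})$, and scale back.
This produces $g_J$, which is $O(1)$-adapted to $J$, and weights $\omega_{J'}$. Since $T_Jz=K^{-b}z$ for $z\in\cF_1$, properties (b) and (d) become
\begin{equation}\label{eq:bd}
\omega_{J'}(x)\lesssim G_{J'}(x),\qquad
K^{-(b+1)d}\int_{[-K^{b+1},K^{b+1}]^d}G_J(x+z)\,dz\lesssim\Omega_J(x):=\sum_{J'\subset J}\omega_{J'}(x).
\end{equation}
Write $g$ and $G$ for the functions attached to the unit cube. Then
\[
g-\sum_\Box f_\Box=\sum_{b=0}^{N-1}\ \sum_{J\in\cP(K^{-b})}\Big(g_J-\sum_{J'\subset J}g_{J'}\Big),
\]
and each bracket is $O(1)$-adapted to $J$.
By (a) and Lemma~\ref{lem:rescale}, $\|g_J\|_p\lesssim K^{\Gamma+\epsilon'}(\sum_{J'\subset J}\|g_{J'}\|_p^q)^{1/q}$ for any fixed $\epsilon'>0$.
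To estimate the $b$-th term, apply Lemma~\ref{lem:rescale} at scale $K^{-b}$, then (a), and then the last inequality $N-b-1$ times. With $\epsilon'=\beta/(4mN)$ this gives
\begin{equation}\label{eq:narrow}
\Big\|g-\sum_\Box f_\Box\Big\|_p\lesssim K^{N(\Gamma+\epsilon')}\rho^{\beta/2}=\delta^{-\Gamma+\beta/(4mN)}.
\end{equation}

\begin{proposition}\label{prop:broad}
If $\rho$ is small enough, then $\|g\|_p\le\delta^{-\gamma-2\epsilon}$.
\end{proposition}
\begin{proof}
We may assume that $g\ne0$. By \eqref{eq:envelope}, there is a finite set $\Sigma\subset\Z^n$ with $\|g\|_p^p\lesssim\sum_{x\in\Sigma}G(x)^{p/2}$.
Choose $x\in\Sigma$ at random, with probability proportional to $G(x)^{p/2}$. Let $J_0=[0,1)^d$.
Given $x$ and $J_b$, choose $J_{b+1}\in\cP(J_b,K^{-b-1})$ with probability $\omega_{J_{b+1}}(x)/\Omega_{J_b}(x)$.
This is well defined. Indeed, each $G_J$ is either identically zero or everywhere positive, and by \eqref{eq:bd}, $G_{J_b}>0$ implies $\Omega_{J_b}(x)>0$ and then $G_{J_{b+1}}>0$.
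By (c), Proposition~\ref{prop:entropy} applies to $(x,J_N)$. We use the notation \eqref{eq:h} and put
\[
u_b:=\E\log G_{J_b}(x).
\]

For fixed $\xi$, call the level sets of the map $x\mapsto Y_\lambda$ on $\R^n$ the \emph{$\lambda$-cells}.
A $b\bt$-cell has volume $K^{b\cK(\cF)}$. By \eqref{eq:Xy} with $s=0$, its image under $T_{J_b}$ has diameter $O(1)$.
So, by \eqref{eq:envelope}, $G_{J_b}$ is constant on each $b\bt$-cell up to a bounded factor.

\medskip\noindent\emph{The top scale.}
A $0$-cell contains $O(1)$ points of $\Z^n$, so $\Ent(x)\le\Inf(x;\xi)+h(0)+o(1)$. The equality case of \eqref{eq:Gibbs} gives
\begin{equation}\label{eq:top}
\log\|g\|_p\le\frac{u_0}2+\frac{h(0)+\Inf(x;\xi)}p+o(1).
\end{equation}

\medskip\noindent\emph{From one scale to the next.}
Let $b<N$. Condition on $\xi$ and on the $(b\bt+e_1)$-cell $C^*$ that contains $x$. This cell is a union of $K^d$ many $b\bt$-cells $C$.
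Adding $z\in\cF_1$ to $x$ adds $z$ to $y_1$ and does not change the other $y_j$.
So for every $x'\in C^*$ and every $C$, the set of $z\in[-K^{b+1},K^{b+1}]^d$ with $x'+z\in C$ has measure $K^{bd}$. By \eqref{eq:bd},
\[
\sum_{C\subset C^*}\sup_CG_{J_b}\lesssim K^d\inf_{x'\in C^*}\Omega_{J_b}(x').
\]
Apply \eqref{eq:Gibbs} to the conditional law of the cell $C$ containing $x$, with weight $\sup_CG_{J_b}$, and take expectations. We get
\[
u_b+\Delta_1h(b\bt)\le d+\E\log\Omega_{J_b}(x)+o(1).
\]
By the choice of $J_{b+1}$ and \eqref{eq:bd},
\[
\E\log\Omega_{J_b}(x)=\E\log\omega_{J_{b+1}}(x)+\Ent(J_{b+1}\mid x,J_b)\le u_{b+1}+\Ent(J_{b+1}\mid x,J_b)+o(1).
\]
Summing over $b$ and using the chain rule gives
\begin{equation}\label{eq:middle}
u_0\le u_N+Nd-\sum_{b=0}^{N-1}\Delta_1h(b\bt)+\Ent(\xi)-\Inf(x;\xi)+o(1).
\end{equation}

\medskip\noindent\emph{The bottom scale.}
Condition on $J_N=\Box$. By \eqref{eq:envelope}, the sum of $\sup_CG_\Box^{p/2}$ over all $N\bt$-cells $C$ is $\lesssim K^{-N\cK(\cF)}\|f_\Box\|_p^p$.
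Apply \eqref{eq:Gibbs} first to the cell containing $x$, and then to $J_N$ with weight $\|f_\Box\|_p^q$. This gives
\begin{equation}\label{eq:bottom}
\frac{u_N}2+\frac{h(N\bt)}p\le\E\log\|f_{J_N}\|_p-\frac{N\cK(\cF)}p+o(1)\le-\frac{\Ent(\xi)}q-\frac{N\cK(\cF)}p+o(1).
\end{equation}

\medskip
Combining \eqref{eq:top}, \eqref{eq:middle} and \eqref{eq:bottom}, we obtain
\begin{multline*}
\log\|g\|_p\le N\Big(\frac d2-\frac{\cK(\cF)}p\Big)+\Big(\frac12-\frac1q\Big)\Ent(\xi)\\
+\Big[\frac{h(0)-h(N\bt)}p-\frac12\sum_{b=0}^{N-1}\Delta_1h(b\bt)-\Big(\frac12-\frac1p\Big)\Inf(x;\xi)\Big]+o(1).
\end{multline*}
By Proposition~\ref{prop:entropy}, the bracket is at most $N(\kappa+\epsilon)$. Also $\Ent(\xi)\le Nd$ and $q\ge2$. Finally, by \eqref{eq:kappa},
\[
\frac d2-\frac{\cK(\cF)}p+d\Big(\frac12-\frac1q\Big)+\kappa=\max_{L\le\R^d}\Big(d\Big(\frac12-\frac1q\Big)+\frac{\dim L}2-\frac{\cK(\R^d,L)}p\Big)\le\gamma.
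\]
So $\log\|g\|_p\le N(\gamma+\epsilon)+o(1)$, uniformly in the functions $f_\Box$.
\end{proof}

\subsection{Proof of the upper bound}
By \eqref{eq:narrow} and Proposition~\ref{prop:broad}, for every $R$ and all $R$-adapted $f_\Box$,
\[
\Big\|\sum_{\Box\in\cP(\delta)}f_\Box\Big\|_p\lesssim\big(\delta^{-\Gamma+\beta/(4mN)}+\delta^{-\gamma-2\epsilon}\big)\Big(\sum_\Box\|f_\Box\|_p^q\Big)^{1/q}
\]
whenever $\delta$ is a sufficiently high power of $2^{-mN}$.
Every small dyadic $\delta$ is within a bounded factor of a larger scale of this form. Grouping boundedly many cubes, we get the same inequality for all $\delta$.
Hence
\[
\Gamma\le\max\Big(\Gamma-\frac\beta{4mN},\ \gamma+2\epsilon\Big)<\Gamma.
\]
So \eqref{eq:contra} is false, and $\Gamma\le\gamma$. \qed

\section{Lower bounds in Theorem~\ref{thm:main}}\label{sec:lower}

Fix $L\le H\le\R^d$, with $d'=\dim H$ and $d''=\dim L$.
We construct functions that add up coherently along $L$ and with random signs in the other directions of $H$.

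Let $v_1,\dots,v_d$ be an orthogonal basis of vectors of length $2d\delta$, of which the first $d''$ span $L$ and the first $d'$ span $H$. For a small constant $c>0$ let
\[
\Xi=\Big\{\sum_{i\le d'}m_iv_i:\ m_i\in\Z,\ 0\le m_i<c/\delta\Big\}.
\]
Let $\xi_0\in[1/4,3/4]^d$. The points of $\xi_0+\Xi$ lie in distinct cubes of $\cP(\delta)$.

Let $V$ be the space of $x\in\R^n$ such that $(x\cdot\Phi)|_H$ is $L$-invariant, and let $\Theta$ be the orthogonal projection onto $V^\perp$.
The space $V$ is preserved by $\Dil_\delta$, and by $\tau_a$ for $a\in H$.
On the quotient $\R^n/V\cong\cF|_H/(\cF|_H)^L$, these maps have determinants $\delta^{\cK(H,L)}$ and $1$.
We use the variable $x'=\tau_{\xi_0}x$, which has Jacobian $1$, and write $x'=x_V+x_\perp\in V\oplus V^\perp$.
Let $\phi$ be a Schwartz function on $\R^n$ with compact Fourier support and $\phi(0)=1$. For $a\in\Xi$ put
\[
f_a(x):=\pm\,e\big(x\cdot\Phi(\xi_0+a)\big)\,\phi(\Theta\Dil_\delta\tau_ax')\,\phi(\delta^kx').
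\]
The sign depends only on the coset $a+L$, and different cosets have independent random signs.

Let $\Box\in\cP(\delta)$ contain $\xi_0+a$. Then $\Dil_\delta\tau_a\tau_{\xi_0}=\tau_{a'}T_\Box$ for some $a'\in[0,1]^d$. Together with \eqref{eq:Tnorm}, this shows that $f_a$ is $O(1)$-adapted to $\Box$.
Since $\Theta\Dil_\delta\tau_ax'=\Theta\Dil_\delta\tau_ax_\perp$, we have
\begin{equation}\label{eq:lower1}
\|f_a\|_p\lesssim\delta^{-(k\dim V+\cK(H,L))/p}.
\end{equation}
By \eqref{eq:T},
\[
x\cdot\Phi(\xi_0+a)=x\cdot\Phi(\xi_0)+x_V\cdot\Phi(a)+x_\perp\cdot\Phi(a),
\]
and the middle term depends only on $a+L$.
Consider the region $|x_V|\le c\delta^{-k}$, $|x_\perp|\le c$. There the last term is small, and both factors $\phi$ are close to $1$.
So the sum of $f_a(x)$ over one coset has size $\sim\delta^{-d''}$. There are $\sim\delta^{-(d'-d'')}$ cosets, and hence on this region
\[
\E\Big|\sum_af_a(x)\Big|^p\ge\Big(\E\Big|\sum_af_a(x)\Big|^2\Big)^{p/2}\gtrsim\delta^{-p(d'+d'')/2}.
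\]
Therefore, for some choice of signs,
\begin{equation}\label{eq:lower2}
\Big\|\sum_af_a\Big\|_p\gtrsim\delta^{-(d'+d'')/2-k\dim V/p}.
\end{equation}
Since $|\Xi|\sim\delta^{-d'}$, Lemma~\ref{lem:rescale} with \eqref{eq:lower1} and \eqref{eq:lower2} gives
\[
\Gamma_{q,p}(\cF)\ge\frac{d'+d''}2-\frac{d'}q-\frac{\cK(H,L)}p.
\]
This completes the proof of \eqref{eq:main}. \qed

\section{The range \texorpdfstring{$q>p$}{q>p}}\label{sec:q>p}

H\"older's inequality on $\cP(\delta)$ gives $\Gamma_{q,p}(\cF)\le\Gamma_{p,p}(\cF)+d(1/p-1/q)$.

For the converse, note that the constants in \eqref{eq:lower1} and \eqref{eq:lower2} are uniform in $\xi_0$.
Carry out the construction of Section~\ref{sec:lower} for each of the $\sim\delta^{-(d-d')}$ points
\[
\xi_0=\Big(\frac12,\dots,\frac12\Big)+\sum_{i>d'}m_iv_i,\qquad m_i\in\Z,\quad0\le m_i<c/\delta.
\]
All the cubes that occur are distinct.
Translate the families belonging to different $\xi_0$ far apart in $\R^n$. This does not change Fourier supports, and in the limit the $p$-th powers of the norms in \eqref{eq:lower2} add. We obtain
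\begin{align*}
\Gamma_{q,p}(\cF)&\ge\frac{d-d'}p+\frac{d'+d''}2-\frac dq-\frac{\cK(H,L)}p\\
&=d'\Big(\frac12-\frac1p\Big)+\frac{d''}2-\frac{\cK(H,L)}p+d\Big(\frac1p-\frac1q\Big).
\end{align*}
Taking the maximum over $L\le H$ and using \eqref{eq:main} with $q=p$ finishes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
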